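\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\HH}{\mathcal H}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title[Random data NLW of arbitrary degree and dimension]
{Nonlinear wave equations of arbitrary degree and dimension with rough random initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

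\begin{abstract}
We study the nonlinear wave equation with a polynomial nonlinearity of degree $p$ on the torus $\T^d$, for arbitrary $d\ge3$ and $p\ge3$. We prove almost sure local well-posedness for the Gaussian randomization of any data in $H^s\times H^{s-1}$, $s>0$. After Wick renormalization, the result extends to the standard Gaussian data of any regularity $s>-\frac1{p-1}$. Neither condition involves the dimension, and the energy-supercritical equations are included. The proof combines a second order expansion and multilinear dispersive smoothing with a new probabilistic passage from $L^2$-bounds to $L^\infty$-bounds. The solution is obtained as a convergent series of polynomials in the initial data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{SEC:1}

\subsection{Nonlinear wave equations with random initial data}

We consider the following nonlinear wave equation (NLW) on $\T^d=(\R/2\pi\Z)^d$, $d\ge3$:
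\begin{equation}\label{NLW}
\begin{cases}
\dt^2u+(1-\Delta)u+F(u)=0\\
(u,\dt u)|_{t=0}=(u_0,u_1).
\end{cases}
\end{equation}
Here $F(u)=\sum_{k=0}^pc_ku^k$, $p\ge3$, has arbitrary real coefficients. Thus \eqref{NLW} covers the wave and Klein-Gordon equations, focusing or defocusing. Given real distributions $f_0,f_1$, we take as initial data
\begin{equation}\label{data}
(u_0,u_1)=\sum_{n\in\Z^d}\big(g_n\widehat f_0(n),\,h_n\widehat f_1(n)\big)e^{in\cdot x},
\end{equation}
where $g_n,h_n$ are standard complex Gaussian random variables, independent except for $g_{-n}=\overline{g_n}$ and $h_{-n}=\overline{h_n}$. We write $\HH^s=H^s(\T^d)\times H^{s-1}(\T^d)$ and
\[
a_n=|\widehat f_0(n)|+\jb n^{-1}|\widehat f_1(n)|,\qquad
z(t)=\cos(t\jb\nabla)u_0+\frac{\sin(t\jb\nabla)}{\jb\nabla}u_1 .
\]

Suppose first that $(f_0,f_1)\in\HH^s$ with $s>0$. The linear solution $z$ is then almost surely continuous, and the residual term in the first order expansion $u=z+v$ has regularity $s+1$. The deterministic local theory applies to $v$ only if
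\begin{equation}\label{barrier}
s+1\ge s_{\rm crit}:=\frac d2-\frac2{p-1}.
\end{equation}
For energy-supercritical equations ($s_{\rm crit}>1$) this leaves out an interval of positive $s$, whose length grows with $d$. In that interval the data are bounded functions and the equation has its classical meaning, but the existence of unique solutions has remained open. Our first goal is to remove the restriction \eqref{barrier}.

Our second goal is to treat distributional data. If $a_n\sim\jb n^{\alpha-\frac d2}$ with $\alpha\ge0$, then $z$ has regularity $-\alpha-\eps$ for every $\eps>0$ and is not a function, so the nonlinearity has to be renormalized. Let $\pi_N$ be the projection onto the frequencies $\{|n|\le N\}$, let $z_N=\pi_Nz$, and let $H_k(\,\cdot\,;\sigma)$ be the Hermite polynomial of degree $k$ and variance $\sigma$. We study
\begin{equation}\label{NLWN}
\begin{cases}
\dt^2u_N+(1-\Delta)u_N+F_N(u_N)=0\\
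(u_N,\dt u_N)|_{t=0}=(\pi_Nu_0,\pi_Nu_1),
\end{cases}
\qquad F_N(u)=\sum_{k=0}^pc_kH_k(u;\sigma_N(t)),
\end{equation}
under either of the following hypotheses.
\begin{itemize}
\item[(A)] $(f_0,f_1)\in\HH^s$ for some $s>0$, and $\sigma_N=0$, so that $F_N=F$.
\item[(B)] $a_n\les\jb n^{\alpha-\frac d2}$ for some $0\le\alpha<\frac1{p-1}$, and $\sigma_N(t)=\E[z_N(t,x)^2]$.
\end{itemize}

\begin{theorem}\label{THM:1}
Let $d\ge3$ and $p\ge3$, and assume \textup{(A)} or \textup{(B)}. There exist $C,c>0$ such that, for each $0<T\le\frac12$, the following holds on an event $\Omega_T$ with
\[
\PP(\Omega_T^c)\le C\exp\big(-c|\log T|^{1/3}\big).
\]
For every $N\in\N$, the smooth solution $u_N$ to \eqref{NLWN} exists on $[-T,T]$, and $u_N-z_N$ converges uniformly on $[-T,T]\times\T^d$ as $N\to\infty$. Moreover:

\smallskip\noindent
\textup{(i)} Under \textup{(A)}, $u_N$ converges uniformly to a solution $u$ of \eqref{NLW} with $(u,\dt u)\in C([-T,T];\HH^s)$. This solution is unique in $L^\infty([-T,T]\times\T^d)$.

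\smallskip\noindent
\textup{(ii)} Under \textup{(B)}, $u_N$ converges in $C([-T,T];W^{-\alpha-\eps,\infty}(\T^d))$ for every $\eps>0$. The limit solves the renormalized equation, and is unique, in the sense of Remark~\ref{REM:uniq}.

\smallskip\noindent
In particular, these conclusions hold almost surely with a random time $T>0$.
\end{theorem}

The random data theory for NLW was developed by Burq and Tzvetkov \cite{BT1,BT2}, following Bourgain \cite{Bo}. Strong global solutions were then constructed for larger powers and dimensions, up to the energy-critical equations; see \cite{SX,Poc,OP}. Beyond that point, Burq, Thomann, and Tzvetkov \cite{BTT} (cubic equation, high dimensions) and Latocca \cite{Lat} ($d=3$, large powers) obtained global weak solutions by compactness. Their arguments do not give uniqueness in the energy-supercritical case. Part (i) gives local existence and uniqueness for all $s>0$, which is, up to the endpoint, the whole range in which the data are functions.

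For distributional data in dimensions $d\ge3$, the known results that we are aware of concern $d=3$ and nonlinearities of degree at most three. Gubinelli, Koch, and Oh \cite{GKO} treated the quadratic equation. For the cubic equation, Oh, Pocovnicu, and Tzvetkov \cite{OPT} reached $\alpha<\frac14$. Oh, Wang, and Zine \cite{OWZ}, adapting estimates of Bringmann \cite{Br2}, reached $\alpha<\frac12$.\footnote{The parameter called $\alpha$ in \cite{OWZ} is our $\frac12-\alpha$.} The case $\alpha=\frac12$ is contained in the work of Bringmann, Deng, Nahmod, and Yue \cite{BDNY}. Part (ii) reproduces the range of \cite{OWZ} when $d=p=3$, and to our knowledge it is new for every other pair $(d,p)$. For instance, it gives $\alpha<\frac12$ for the cubic equation in all dimensions and $\alpha<\frac14$ for the quintic equation on $\T^3$.

For Schr\"odinger equations, a theory covering all dimensions and all odd powers is due to Deng, Nahmod, and Yue \cite{DNY2}; see also \cite{Luo}. It is based on random tensors, which we do not use.

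\begin{remark}
Theorem \ref{THM:1} does not cover the whole range suggested by the probabilistic scaling heuristics \cite{DNY3}, namely $\alpha<\frac3{2(p-1)}$ (up to obstructions from high $\times$ high $\to$ low interactions). At $\alpha=\frac1{p-1}$, our estimate of the term $\Psi_{p-1,N}$ in Lemma \ref{LEM:contr} diverges logarithmically. For $d=p=3$, this is where a second counterterm enters in \cite{BDNY}. We also make no claim about global existence.
\end{remark}

\begin{remark}
(i) We use that the law of \eqref{data} is Gaussian and translation invariant. The works \cite{BT2,BTT} allow more general randomizations.

(ii) The pointwise bound in (B) cannot be replaced by a Sobolev condition. Let $f_1=0$, and let $\widehat f_0$ be the indicator function of $\{\pm(2^k,0,\dots,0):k\in\N\}$. Then $f_0\in H^s$ for all $s<0$, but the variance of $\int_0^1\!\int_{\T^d}H_2(z_N;\sigma_N)\,dx\,dt$ tends to infinity.
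\end{remark}

\subsection{Outline of the proof}

Write $\Box=\dt^2+1-\Delta$, and let
\[
\I f(t)=\int_0^t\frac{\sin((t-t')\jb\nabla)}{\jb\nabla}f(t')\,dt' .
\]
The starting point is the key idea of \cite{OWZ}. One expands to second order, gains half a derivative on the stochastic terms by multilinear dispersion, and estimates their products with the unknown under $\I$, with no paracontrolled ansatz. Accordingly, we write $u_N=Z_N+v_N$, where $Z_N=z_N$ under (A), and
\[
Z_N=z_N-c_p\Psi_N,\qquad\Psi_N=\I\big(H_p(z_N;\sigma_N)\big)
\]
under (B).

Fix a smooth even function $0\le\chi\le1$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Set $\chi_T(t)=\chi(t/T)$ and $\J f=\chi\,\I f$. Define the random fields $\xi_{j,N}$ by the polynomial identity
\begin{equation}\label{xi}
\chi_T\big(F_N(Z_N+v)+\Box Z_N\big)=\sum_{j=0}^p\xi_{j,N}\,v^j .
\end{equation}
Then $u_N$ solves \eqref{NLWN} on $[-T,T]$ provided that
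\begin{equation}\label{veq}
v_N=-\sum_{j=0}^p\J\big(\xi_{j,N}\,v_N^j\big).
\end{equation}

In \cite{OWZ}, the residual term has regularity just above $\frac12=s_{\rm crit}$, and Strichartz estimates close the argument. For general $(d,p)$ it still has regularity about $\frac12$, which may be far below $s_{\rm crit}$. We therefore use two Fourier restriction norms, $X^\gamma$ based on $L^2_x$ and $Y^\gamma$ based on $L^\infty_x$. For $0<\beta<\frac12$, they satisfy
\begin{equation}\label{multi}
\|\J(\xi v_1\cdots v_j)\|_{X^{1-\beta}}\les\|\xi\|_{Y^{-\beta}}\|v_1\|_{X^{1/2}}\prod_{i=2}^j\|v_i\|_{Y^{1/2}},
\end{equation}
and multilinear smoothing places $\xi_{j,N}$ in $Y^{-\beta}$ for some such $\beta$. This does not close by itself: the output lies in an $X$-space, and the wave propagator is unbounded on $L^\infty$.

We recover the $Y$-norm by probability. We expand $v_N=\sum_{W\ge1}v_N^{(W)}$, giving weight $w$ to the part of $\xi_{j,N}$ created by the frequencies of size $2^w$. The term $v_N^{(W)}$ is a polynomial in the data, and its degree in the frequencies above $2^{\sqrt W}$ is only $O(\sqrt W)$. Using this and translation invariance, we show that passing from $X^{1-\beta}$ to $Y^{1/2}$ costs a factor $e^{O(W^{2/3})}$, outside a small event. In \eqref{multi} we are free to choose which factor is measured in $X^{1/2}$, and we choose the one of largest weight. The concavity of $W\mapsto W^{2/3}$ then absorbs the losses from the other factors.

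\begin{remark}
Conditioning on low frequencies, and using the randomness of the high frequencies only, goes back to Bringmann \cite{Br1} and to Deng, Nahmod, and Yue \cite{DNY1,DNY2}. The majorant argument is reminiscent of Siegel's treatment of small divisors \cite{Sie}. Our spaces are variants of those of Klainerman and Machedon \cite{KM}. Other physical-space and $L^\infty$-based approaches to random wave equations appear in \cite{Zine,FZ}. In \cite{Liu}, an $L^\infty$-bound is derived from an invariant Gibbs measure, which is not available here. The counting estimates in Appendix \ref{SEC:A} are $d$-dimensional forms of estimates in \cite{Br2}.
\end{remark}

\noindent$\bullet$ {\bf Organization of the paper.}
Section \ref{SEC:2} contains the function spaces, the proof of \eqref{multi}, and the facts on Gaussian polynomials that we use. In Section \ref{SEC:3}, we state the bounds on the stochastic terms, establish the passage from $L^2$ to $L^\infty$, and prove Theorem~\ref{THM:1}. The stochastic terms are estimated in Section \ref{SEC:4}, with the help of the counting estimates proved in Appendix~\ref{SEC:A}.

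\section{Notations and basic lemmas}\label{SEC:2}

Tori carry the normalized Lebesgue measure. The letters $K,L,M,N_j,M_j$ denote dyadic numbers $\ge1$, whereas $N$ is any positive integer. Implicit constants may depend on $d$, $F$, $(f_0,f_1)$, and the fixed exponents, but not on $T$ or $N$. Functions supported in $\{|t|\le2\}$ are regarded as $2\pi$-periodic in time, that is, as functions on $\T^{1+d}$, with dual variables $(\tau,n)\in\Z\times\Z^d$.

\subsection{Function spaces and deterministic estimates}

Let $\varrho(\tau,n)=\big||\tau|-\jb n\big|$. Set $\psi_1=\chi$ and $\psi_L=\chi(\cdot/L)-\chi(2\cdot/L)$ for $L\ge2$. Let $Q_L$ be the multiplier with symbol $\psi_L(\varrho)$. Let $P_M$ be the projection onto $\{M\le\jb n<2M\}$, and $P_{\le K}=\sum_{M\le K}P_M$. For $L\le K$, we define
\[
\Delta_{K,L}=P_KQ_L\quad(L<K),\qquad\Delta_{K,K}=P_{\le K}Q_K .
\]
These operators sum to the identity. On the Fourier support of $\Delta_{K,L}$, we have $|\tau|+\jb n\sim K$ and $1+\varrho\sim L$. For $\gamma\in\R$, set
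\[
\|f\|_{X^\gamma}=\sup_{K,L}\,(KL)^\gamma\|\Delta_{K,L}f\|_{L^\infty_tL^2_x},\qquad
\|f\|_{Y^\gamma}=\sup_{K,L}\,(KL)^\gamma\|\Delta_{K,L}f\|_{L^\infty_{t,x}},
\]
and let $X^\gamma$ and $Y^\gamma$ be the closures of $C^\infty(\T^{1+d})$ in these norms. Note that $Y^\gamma\subset X^\gamma$ and $Y^{1/2}\subset C(\T^{1+d})$. We will use Bernstein's inequality, which holds uniformly in $q\ge2$:
\begin{equation}\label{Bern}
\|\Delta_{K,L}f\|_{L^\infty_{t,x}}\les K^{\frac{d+1}q}\|\Delta_{K,L}f\|_{L^q_{t,x}}.
\end{equation}

\begin{lemma}\label{LEM:mult}
For $n\in\Z^d$, let $m_n\in C^2([0,\infty))$ be supported in an interval of length $O(L)$, with $|m_n^{(j)}|\les L^{-j}$ for $j=0,1,2$. Then the multiplier with symbol $m_n(|\tau|)$ acts on the $n$-th spatial Fourier coefficient by convolution in $t\in\T$ with a kernel $k(t,n)$, where
\[
\sup_n|k(t,n)|\le\mathsf k_L(t),\qquad\|\mathsf k_L\|_{L^1(\T)}\les1,\qquad\|\mathsf k_L\|_{L^\infty(\T)}\les L .
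\]
In particular, it is bounded on $L^\infty_tL^2_x$. This applies to $Q_L$ and to $\Delta_{K,L}$.
\end{lemma}

\begin{proof}
The function $\tau\mapsto m_n(|\tau|)$ on $\R$ has $L^1$-norm $O(L)$. Its second derivative is a measure of mass $O(L^{-1})$, including the possible point mass at $0$. Hence its inverse Fourier transform is $O(L\jb{Lt}^{-2})$, and we periodize. Boundedness follows from Minkowski's inequality and Plancherel's identity in $x$.
\end{proof}

\begin{lemma}[product estimate]\label{LEM:prod}
Let $0<\beta<\frac12$. Then
\[
\|fg\|_{X^{-\beta}}\les\min\big(\|f\|_{Y^{-\beta}}\|g\|_{X^{1/2}},\ \|f\|_{X^{-\beta}}\|g\|_{Y^{1/2}}\big).
\]
\end{lemma}

\begin{proof}
We may take $f,g$ smooth and the minimum equal to $1$. By Lemma \ref{LEM:mult} and H\"older's inequality,
\[
\big\|\Delta_{K,L}(\Delta_{K_1,L_1}f\cdot\Delta_{K_2,L_2}g)\big\|_{L^\infty_tL^2_x}\les(K_1L_1)^\beta(K_2L_2)^{-\frac12}.
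\]
The function $\varrho$ is even and Lipschitz on $\R^{1+d}$. Hence this term vanishes unless
\[
K_1\les K+K_2,\qquad L_1\les L+K_2,\qquad L_1\les L_2+K .
\]
If $K_2\le K$, these give $K_1\les K$ and $L_1\les LK_2$. If $K_2>K$, they give $K_1\les K_2$ and $L_1\les KL_2$. In both cases, the sum of $(K_1L_1)^\beta$ over the admissible $K_1,L_1$ is $\les(KL)^\beta(K_2L_2)^\beta$. Since $\beta<\frac12$, we can sum over $K_2,L_2$.
\end{proof}

\begin{lemma}[linear estimate]\label{LEM:lin}
Let $0<\beta<\frac12$. Then $\|\J f\|_{X^{1-\beta}}\les\|f\|_{X^{-\beta}}$.
\end{lemma}

\begin{proof}
Let $f$ be smooth with $\|f\|_{X^{-\beta}}=1$. For $L\ge2$, the function $e^{\pm it\jb\nabla}P_MQ_Lf$ is a finite sum of exponentials in $t$ with frequencies of modulus at least $L/2$. We obtain a primitive by convolving it on $\R$ with the kernel whose Fourier transform is $(1-\chi(4\tau/L))/(i\tau)$. This kernel has $L^1$-norm $O(L^{-1})$. Bounding the term $L=1$ trivially, we get, for $|t|\le2$,
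\[
\Big\|\int_0^te^{\pm it'\jb\nabla}P_Mf(t')\,dt'\Big\|_{L^2}\les\sum_LL^{-1}\big(L\max(M,L)\big)^\beta\les M^\beta,
\]
where we used $2\beta<1$. Therefore
\begin{equation}\label{energy}
\sup_{|t|\le2}\big(M\|P_M\I f(t)\|_{L^2}+\|P_M\dt\I f(t)\|_{L^2}\big)\les M^\beta .
\end{equation}
This gives the required bound for the blocks $\Delta_{K,1}\J f$.

Next, we have $\Box\J f=\chi f+2\chi'\dt\I f+\chi''\I f$. Lemma \ref{LEM:prod} and \eqref{energy} then show that $\|\Box\J f\|_{X^{-\beta}}\les1$. Let $L\ge2$. Choose a smooth cutoff $\widetilde\psi_L$ equal to $1$ on the support of $\psi_L$ and supported in $\{L/4\le|\cdot|\le4L\}$. For $n$ in the range of $\Delta_{K,L}$, the symbol
\[
\frac{KL\,\widetilde\psi_L(\varrho)}{(\jb n-|\tau|)(\jb n+|\tau|)}
\]
satisfies the hypotheses of Lemma \ref{LEM:mult}, since $\jb n+|\tau|\gtrsim K$ on its support. Hence
\[
\|\Delta_{K,L}\J f\|_{L^\infty_tL^2_x}\les(KL)^{-1}\|\Delta_{K,L}\Box\J f\|_{L^\infty_tL^2_x}\les(KL)^{\beta-1}.\qedhere
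\]
\end{proof}

We obtain \eqref{multi} by applying the first bound of Lemma \ref{LEM:prod} to $\xi v_1$, the second bound to each further factor, and then Lemma \ref{LEM:lin}.

\subsection{Tools from stochastic analysis}

We view the real and imaginary parts of the $g_n,h_n$ as independent real Gaussian variables. The following two inequalities hold in any number of variables.

\begin{lemma}\label{LEM:poly}
Let $\Theta\ne0$ be a real polynomial of degree at most $D\ge1$ in independent Gaussian variables.

\noindent\textup{(i) (Wiener chaos estimate, \cite[Chapter 5]{Jan})} $\|\Theta\|_{L^q(\Omega)}\le(q-1)^{D/2}\|\Theta\|_{L^2(\Omega)}$ for $q\ge2$.

\noindent\textup{(ii) (Carbery-Wright inequality, \cite[Theorem 8]{CW})} There is an absolute constant $C_0$ such that $\PP\big(|\Theta|\le\lambda\|\Theta\|_{L^2(\Omega)}\big)\le C_0D\lambda^{1/D}$ for all $\lambda>0$.
\end{lemma}

For $y\in\T^d$, let $S_y$ be the substitution $(g_n,h_n)\mapsto e^{in\cdot y}(g_n,h_n)$. It preserves the law of each pair $(g_n,h_n)$. By a \emph{polynomial field} we mean a real function $f(t,x)$ which is a polynomial in finitely many $g_n,h_n$, has coefficients smooth in $(t,x)$, and is sent to $f(t,x+y)$ by $S_y$. The fields $z_N$, $\Psi_N$, $\xi_{j,N}$ are examples. The class is closed under products, under $\J$ and $\Delta_{K,L}$, and under projection onto a Wiener chaos.

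For a polynomial field, $\E|f(t,x)|^2$ is independent of $x$, and $\widehat f(t,n)$ is orthogonal in $L^2(\Omega)$ to $\widehat f(t',n')$ whenever $n\ne n'$. In particular, Lemma \ref{LEM:mult} and Minkowski's inequality give
\begin{equation}\label{triv}
\|\Delta_{K,L}(\chi_Tf)(t,x)\|_{L^2(\Omega)}\les\min(1,LT)\sup_{|t'|\le1}\|P_{\le K}f(t',x)\|_{L^2(\Omega)} .
\end{equation}

Let $I_k$ denote the multiple Wiener integral of order $k$. It satisfies $\E|I_k(b)|^2\le k!\|b\|^2$, with equality for symmetric $b$. The Wick product is defined by $I_k(b)\diamond I_\ell(b')=I_{k+\ell}(b\otimes b')$. If $Z=I_1(e)$ and $\sigma=\E Z^2$, then $H_k(Z;\sigma)=I_k(e^{\otimes k})$. For any polynomial $B$, the product formula \cite[Proposition 1.1.3]{Nua} then reads
\begin{equation}\label{Wick}
H_k(Z;\sigma)\,B=\sum_{r=0}^k\binom kr H_{k-r}(Z;\sigma)\diamond\partial_e^rB,
\end{equation}
where $\partial_e$ is the derivative in the direction $e$.

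\section{Local well-posedness}\label{SEC:3}

\subsection{On the stochastic terms}

For $N\in\N\cup\{\infty\}$, we set
\[
\xi^{(1)}_{j,N}=\xi_{j,N\wedge2},\qquad
\xi^{(w)}_{j,N}=\xi_{j,N\wedge2^w}-\xi_{j,N\wedge2^{w-1}}\quad(w\ge2),
\]
so that $\xi_{j,N}=\sum_w\xi^{(w)}_{j,N}$ for finite $N$. Each $\xi^{(w)}_{j,N}$ is a polynomial field of degree at most $p^2$. It involves only the $g_n,h_n$ with $|n|\le2^w$, and it does not depend on $N$ once $N\ge2^w$. The next proposition is proved in Section \ref{SEC:4}.

\begin{proposition}\label{PROP:sto}
Assume \textup{(A)} or \textup{(B)}. There exist $0<\beta<\frac12$ and $\theta>0$ such that
\[
\Xi:=\sum_{j=0}^p\sum_{w\ge1}2^{\theta w}\sup_N\|\xi^{(w)}_{j,N}\|_{Y^{-\beta}}
\qquad\text{satisfies}\qquad\E\,\Xi\les T^\theta
\]
for $0<T\le\frac12$. Moreover, the following holds almost surely. Under \textup{(A)}, $z_N\to z$ uniformly on $[-1,1]\times\T^d$. Under \textup{(B)}, $\Psi_N$ converges uniformly on $[-1,1]\times\T^d$, and $z_N\to z$ in $C([-1,1];W^{-\alpha-\eps,\infty})$ for every $\eps>0$.
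\end{proposition}

\subsection{From $L^2$ to $L^\infty$}

The following proposition is the main new ingredient. It assumes nothing about the moments of the $X^\gamma$-norm. This matters because we will control that norm only on an event about whose structure we know very little.

\begin{proposition}\label{PROP:up}
Let $\gamma>\frac12$ and $D,D_0,M\ge1$. Let $\mathcal F$ be a finite family of polynomial fields on $\T^{1+d}$. Suppose that each has total degree at most $D_0$, and degree at most $D$ in the variables $\{g_n,h_n:|n|>M\}$. Then, for all $A>0$ and $0<\eps<1$,
\[
\PP\Big(\max_{f\in\mathcal F}\|f\|_{X^\gamma}\le A\ \text{ and }\ \max_{f\in\mathcal F}\|f\|_{Y^{1/2}}>\Lambda A\Big)\le2\eps,
\]
where
\[
\Lambda=\Big(\frac{CD\log(3|\mathcal F|)}\eps\Big)^{D+1}(D_0M)^{\frac d2}
\]
and $C$ depends only on $d$ and $\gamma$.
\end{proposition}

\begin{proof}
Call the variables with $|n|\le M$ low and the others high. Let $\PP'$ and $\E'$ denote probability and expectation in the high variables, with the low variables frozen. Let $G=\{\max_f\|f\|_{X^\gamma}\le A\}$. We have $\PP(G\cap\{\PP'(G)\le\eps\})\le\eps$. Hence, by Markov's inequality, it suffices to prove
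\begin{equation}\label{U0}
\E'\max_{f\in\mathcal F}\|f\|_{Y^{1/2}}\le\eps\Lambda A
\end{equation}
for every value of the low variables with $\PP'(G)>\eps$. Fix such a value. For given $f$, $K$, $L$, $t$, write $b(x)=\Delta_{K,L}f(t,x)$.

\smallskip\noindent
$\bullet$ {\bf Step 1: a second moment.}
The quantity $\Theta=\|b\|_{L^2_x}^2$ is a polynomial of degree at most $2D$ in the high variables. On $G$, it is at most $A^2(KL)^{-2\gamma}$. Since $\PP'(G)>\eps$, Lemma \ref{LEM:poly}\,(ii) gives
\begin{equation}\label{U1}
\E'\Theta\le(\E'\Theta^2)^{\frac12}\le\Big(\frac{2C_0D}\eps\Big)^{2D}A^2(KL)^{-2\gamma}.
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 2: a pointwise second moment.}
Let $\rho(x)=\E'b(x)^2$. The value $b(x)$ is obtained from $b(0)$ by applying $S_x$ to all the variables. As $S_x$ preserves the law of the high variables, $\rho(x)$ is obtained from $\E'b(0)^2$ by applying $S_x$ to the low variables only. Now $\E'b(0)^2$ is a polynomial of degree at most $2D_0$ in the $g_n,h_n$ with $|n|\le M$. Hence $\rho$ is a trigonometric polynomial with frequencies in $\{|n|\le2D_0M\}$, however large $K$ may be. Since $\rho\ge0$, each of its Fourier coefficients is bounded by $\int\rho=\E'\Theta$. Therefore
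\begin{equation}\label{U2}
\sup_x\rho(x)\le(5D_0M)^d\,\E'\Theta .
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 3: higher moments.}
Fix $q_0\ge2$ with $\frac{d+1}{q_0}<\gamma-\frac12$, and let $q=q_0+\log|\mathcal F|$, so that $|\mathcal F|^{1/q}\le e$. We apply \eqref{Bern}, Fubini's theorem, and Lemma \ref{LEM:poly}\,(i) in the high variables, followed by \eqref{U2} and \eqref{U1}. This gives
\begin{align*}
\E'\max_f\|\Delta_{K,L}f\|_{L^\infty_{t,x}}
&\les K^{\frac{d+1}q}\Big(\sum_f\int_{\T^{1+d}}\E'|\Delta_{K,L}f|^q\Big)^{\frac1q}\\
&\les K^{\frac{d+1}{q_0}}\,q^{\frac D2}(D_0M)^{\frac d2}\Big(\frac{2C_0D}\eps\Big)^DA\,(KL)^{-\gamma}.
\end{align*}
Multiplying by $(KL)^{1/2}$ and summing over $K$ and $L$, we obtain \eqref{U0}.
\end{proof}

\subsection{Proof of Theorem \ref{THM:1}}

We may assume that $T$ is small, since otherwise the probability bound is trivial for large $C$. Let $\beta$ and $\theta$ be as in Proposition \ref{PROP:sto}.

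\smallskip\noindent
$\bullet$ {\bf Step 1: the expansion.}
For $N\in\N\cup\{\infty\}$ and $W\in\N$, we define recursively
\begin{equation}\label{rec}
v_N^{(W)}=-\sum_{j=0}^p\ \sum_{\substack{w+W_1+\dots+W_j=W\\ w,W_1,\dots,W_j\ge1}}
\J\big(\xi^{(w)}_{j,N}\,v_N^{(W_1)}\cdots v_N^{(W_j)}\big).
\end{equation}
The following properties hold by induction on $W$.
\begin{itemize}
\item[(a)] $v^{(W)}_N$ is a polynomial field, and $v^{(W)}_N=v^{(W)}_\infty$ for $N\ge2^W$.
\item[(b)] For each $m\in\N$, its degree in the variables with $|n|>2^m$ is at most $p^2W/m$.
\item[(c)] Its total degree is at most $p^2W$.
\end{itemize}
For (b), note that the corresponding degree of $\xi^{(w)}_{j,N}$ is $0$ if $w\le m$, and at most $p^2\le p^2w/m$ otherwise.

Let $0<\delta\le\frac12$, to be chosen later. We will apply Proposition \ref{PROP:up} to $\mathcal F_W=\{v^{(W)}_N\}_N$, which has at most $2^W$ elements, with
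\[
\gamma=1-\beta,\quad M=2^{\lceil\sqrt W\rceil},\quad D=p^2\lceil\sqrt W\rceil,\quad D_0=p^2W,\quad\eps=\delta W^{-2}.
\]
The corresponding constant $\Lambda_W$ satisfies $\log\Lambda_W\les\sqrt W\log(2W/\delta)$. Hence
\[
\Lambda_W\le e^{\ell W^{2/3}},\qquad\ell:=C_1\log(1/\delta),
\]
with $C_1\ge2$ independent of $W$ and $\delta$. Put $\lambda=3\ell+3$ and
\[
x_W=e^{-\lambda W^{2/3}},\qquad y_W=e^{-(\lambda-\ell)W^{2/3}}.
\]
By Proposition \ref{PROP:up} with $A=x_W$, there is an event $\Omega'$ with $\PP(\Omega')\ge1-4\delta$ on which, for every $W$,
\begin{equation}\label{impl}
\sup_N\|v^{(W)}_N\|_{X^{1-\beta}}\le x_W\quad\Longrightarrow\quad\sup_N\|v^{(W)}_N\|_{Y^{1/2}}\le y_W .
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 2: the majorant.}
We work on $\Omega'$. Suppose that both bounds in \eqref{impl} hold for all weights smaller than $W$. Consider a term of \eqref{rec} with $j\ge1$, and relabel so that $W_1$ is the largest of $W_1,\dots,W_j$. By \eqref{multi}, its $X^{1-\beta}$-norm is
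\[
\les\|\xi^{(w)}_{j,N}\|_{Y^{-\beta}}\,x_{W_1}\prod_{i=2}^jy_{W_i}.
\]
For $S\ge W_i$, concavity gives $(S+W_i)^{2/3}\le S^{2/3}+\frac23W_i^{2/3}$. Applying this repeatedly, we obtain
\[
W^{2/3}\le w^{2/3}+W_1^{2/3}+\frac23\sum_{i=2}^jW_i^{2/3}.
\]
Since $\frac\lambda3-\ell=1$, it follows that
\[
x_{W_1}\prod_{i=2}^jy_{W_i}\le x_W\,e^{\lambda w^{2/3}}\prod_{i=2}^je^{-W_i^{2/3}}.
\]
The weight $W_1$ is determined by the other weights, and the last product is summable in $W_2,\dots,W_j$. The term with $j=0$ has $w=W$, so its norm is $\les x_We^{\lambda w^{2/3}}\|\xi^{(w)}_{0,N}\|_{Y^{-\beta}}$. Altogether,
\begin{equation}\label{maj}
\sup_N\|v_N^{(W)}\|_{X^{1-\beta}}\le C_2\,x_W\,\Xi\,\sup_{w\ge1}\big(2^{-\theta w}e^{\lambda w^{2/3}}\big)\le C_2\,e^{C_3\lambda^3}\,\Xi\,x_W,
\end{equation}
where $C_2$ and $C_3$ are independent of $W$, $\delta$, and $T$.

We now choose $\delta=\exp(-c|\log T|^{1/3})$, with $c>0$ so small that $e^{C_3\lambda^3}\le T^{-\theta/4}$. Let
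\[
\Omega_T=\Omega'\cap\{\Xi\le T^{\theta/2}\},
\]
from which we also remove the null set in Proposition \ref{PROP:sto}. Then $\PP(\Omega_T^c)\les\delta+T^{\theta/2}\les\delta$. On $\Omega_T$, the right-hand side of \eqref{maj} is at most $C_2T^{\theta/4}x_W\le x_W$. By \eqref{impl} and induction, we conclude that on $\Omega_T$,
\begin{equation}\label{final}
\sup_N\|v_N^{(W)}\|_{Y^{1/2}}\le y_W\le e^{-3W^{2/3}}\qquad\text{for all }W\ge1 .
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Step 3: convergence.}
On $\Omega_T$, the series $v_N=\sum_Wv^{(W)}_N$ converges absolutely in $Y^{1/2}$, and $\|v_N\|_{Y^{1/2}}\le1$. Likewise, $\xi_{j,\infty}:=\sum_w\xi^{(w)}_{j,\infty}$ converges absolutely in $Y^{-\beta}$ and is the limit of $\xi_{j,N}$. Summing \eqref{rec} over $W$, which \eqref{multi} allows, we see that \eqref{veq} holds for every $N\in\N\cup\{\infty\}$. By (a) and \eqref{final},
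\[
\|v_N-v_\infty\|_{Y^{1/2}}\le2\sum_{2^W>N}e^{-3W^{2/3}}\longrightarrow0 .
\]

For finite $N$, the function $v_N$ is continuous and the products in \eqref{veq} are pointwise. Thus $Z_N+v_N$ is a bounded solution to the Duhamel formulation of \eqref{NLWN} on $[-T,T]$. Bounded solutions are unique, by the energy estimate for the difference of two of them and Gronwall's inequality. They also propagate Sobolev regularity, by the Moser estimate
\[
\|F_N(u)\|_{H^r}\le C(\|u\|_{L^\infty})(1+\|u\|_{H^r}),\qquad r\ge0 .
\]
Hence $u_N=Z_N+v_N$ is the smooth solution. The convergence statements of Theorem \ref{THM:1} now follow from Proposition \ref{PROP:sto}.

Under (A), the convergence of $u_N$ is uniform, so the limit $u$ is a bounded solution to \eqref{NLW}. The same two estimates give its uniqueness, and show that $(u-z,\dt(u-z))\in C([-T,T];\HH^{s+1})$. This completes the proof of Theorem \ref{THM:1}.\qed

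\begin{remark}\label{REM:uniq}
Under (B), the limit is $u=z-c_p\Psi+v_\infty$, where $\Psi=\lim\Psi_N$, and $v_\infty$ solves the limiting equation
\[
v=-\sum_{j=0}^p\J(\xi_{j,\infty}v^j).
\]
Here the products are defined by Lemma \ref{LEM:prod}. For small $T$, $v_\infty$ is the only solution in the unit ball of $Y^{1/2}$. Indeed, if $v$ and $\widetilde v$ are two such solutions, then \eqref{multi} gives
\[
\|v-\widetilde v\|_{X^{1/2}}\les\Xi\,\|v-\widetilde v\|_{X^{1/2}}\le T^{\theta/2}\|v-\widetilde v\|_{X^{1/2}}.
\]
\end{remark}

\section{Regularities of the stochastic terms}\label{SEC:4}

In this section, we prove Proposition \ref{PROP:sto}. Under (A), we put $\alpha=0$. In both cases, we fix $\theta>0$ so small that
\begin{equation}\label{par}
\alpha_1:=\alpha+4\theta,\qquad\nu:=(p-1)\alpha_1,\qquad\beta:=\tfrac\nu2+2\theta
\qquad\text{satisfy}\qquad\beta<\tfrac12 .
\end{equation}
Under (A), we also require $3\theta\le s$. Since $p\ge3$, we have $2\alpha_1\le\nu<1$.

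The first two subsections assume (B). We abbreviate $H_k(z_N)=H_k(z_N;\sigma_N)$, and write $n\sim N_j$ for $N_j\le\jb n<2N_j$.

We have $z_N(t,x)=I_1(e_N(t,x))$. In the basis $\{g_n,h_n\}$, the coordinates of $e_N(t,x)$ are, for $|n|\le N$,
\[
\widehat f_0(n)\cos(t\jb n)e^{in\cdot x}\qquad\text{and}\qquad\widehat f_1(n)\jb n^{-1}\sin(t\jb n)e^{in\cdot x}.
\]
Each is a linear combination of the two waves $e^{i(n\cdot x\pm t\jb n)}$, with coefficients bounded by $a_n$.

\subsection{Contractions of the second order process}

Let
\[
\Psi_{r,N}(t,x)=\partial^r_{e_N(t,x)}\Psi_N(t,x),\qquad0\le r\le p-1 .
\]
With $\mathcal C_N(t,x;t',x')=\E[z_N(t,x)z_N(t',x')]$, this means
\begin{equation}\label{Psir}
\Psi_{r,N}(t,x)=\frac{p!}{(p-r)!}\,\I\big(\mathcal C_N(t,x;\cdot)^r\,H_{p-r}(z_N)\big)(t,x).
\end{equation}
This is a polynomial field, and $\Psi_{0,N}=\Psi_N$.

\begin{lemma}\label{LEM:contr}
For $N'\ge N\ge1$ and $|t|\le1$, we have
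\begin{align*}
\|(\Psi_{r,N'}-\Psi_{r,N})(t,x)\|_{L^2(\Omega)}&\les N^{-3\theta},\qquad0\le r\le p-2,\\
\|P_{\le K}(\Psi_{p-1,N'}-\Psi_{p-1,N})(t,x)\|_{L^2(\Omega)}&\les K^{\alpha_1}N^{-3\theta}.
\end{align*}
\end{lemma}

\begin{proof}
Expand \eqref{Psir} in Fourier modes. Let $n_1,\dots,n_r$ be the frequencies of the factors $\mathcal C_N(t,x;\cdot)$, and let $n_{r+1},\dots,n_p$ be those in $H_{p-r}(z_N)$. With $\bar n=n_1+\dots+n_p$, the integral in $t'$ is bounded by a constant times
\begin{equation}\label{Gamma}
\Gamma=\sum_{\eps_0,\dots,\eps_p\in\{\pm1\}}\frac1{\jb{\bar n}\jb\kappa},\qquad
\kappa=\eps_0\jb{\bar n}+\sum_{j=1}^p\eps_j\jb{n_j}.
\end{equation}
Restrict to $n_j\sim N_j$, and let $M_1\ge M_2$ be the two largest of the $N_j$. Only $M_1\gtrsim N$ contributes to the differences. Write $\Av_{n_j}=N_j^{-d}\sum_{n_j\sim N_j}$. By the Wiener isometry and (B), the $L^2(\Omega)$-norm of this piece is $\les M_1^{-4\theta}\,\mathcal W\,\mathcal G$, where
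\[
\mathcal W=\prod_{j\le r}N_j^{2\alpha_1}\prod_{j>r}N_j^{\alpha_1},\qquad
\mathcal G=\Big(\Av_{n_{r+1},\dots,n_p}\big(\Av_{n_1,\dots,n_r}\Gamma\big)^2\Big)^{\frac12}.
\]
We claim that $\mathcal W\mathcal G\les\log(2M_1)$ for $r\le p-2$, and that $\mathcal W\mathcal G\les N_p^{\alpha_1}\log(2M_1)$ for $r=p-1$.

\smallskip\noindent
$\bullet$ {\bf Case 1:} $r=0$. By Lemma \ref{LEM:A2}\,(i), $\mathcal G\les M_1^{-1}M_2^{-1/2}\log(2M_1)$. On the other hand,
\[
\mathcal W\le M_1^{\alpha_1}M_2^{\nu}\le M_1^{1/2}M_2\le M_1M_2^{1/2}.
\]

\smallskip\noindent
$\bullet$ {\bf Case 2:} $r\ge1$. Relabel so that $N_1=\max_{j\le r}N_j$, and let $M'=\max_{j\ge2}N_j$. By the Cauchy-Schwarz inequality in $n_2,\dots,n_r$ and Lemma \ref{LEM:A2}\,(ii),
\[
\mathcal G\les(N_1M')^{-1}\log(2M_1).
\]
Furthermore,
\[
\mathcal W\le N_1^{2\alpha_1}\,\min(N_1,M')^{2(r-1)\alpha_1}\,(M')^{(p-r)\alpha_1}.
\]
The first and third exponents are at most $1$. If $r\le p-2$, the sum of the three exponents is $(p+r)\alpha_1\le2\nu<2$. We can then distribute the middle exponent between $N_1$ and $M'$, and obtain $\mathcal W\le N_1M'$. If $r=p-1$, we first remove the factor $N_p^{\alpha_1}$. The remaining exponents sum to $2\nu$, and so $\mathcal W\le N_p^{\alpha_1}N_1M'$. This proves the claim.

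\smallskip
When $r=p-1$, the spatial frequency of the piece is $n_p$, so $P_{\le K}$ imposes $N_p\le K$. For each $M_1$, there are $O(\log^{p-1}(2M_1))$ dyadic pieces. Summing over $M_1\gtrsim N$ proves the lemma.
\end{proof}

\subsection{Wick products}

The next lemma expresses the multilinear smoothing. The field $B$ is only assumed to be bounded. The gain comes entirely from the dispersion of the two waves of highest frequency in $H_k(z_N)$.

\begin{lemma}\label{LEM:wick}
Let $1\le k\le p-1$. Let $B$ be a polynomial field of degree at most $p^2$ with $\sup_{|t|\le1}\|B(t,x)\|_{L^2(\Omega)}\le A$. Then, for $N'\ge N\ge1$,
\begin{align*}
\big\|\Delta_{K,L}\big(\chi_T\,H_k(z_N)\diamond B\big)(t,x)\big\|_{L^2(\Omega)}&\les AT^\theta(KL)^{\beta-\theta},\\
\big\|\Delta_{K,L}\big(\chi_T\,(H_k(z_{N'})-H_k(z_N))\diamond B\big)(t,x)\big\|_{L^2(\Omega)}&\les AT^\theta N^{-3\theta}(KL)^{\beta-\theta}.
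\end{align*}
\end{lemma}

\begin{proof}
We may assume that $B$ lies in a single Wiener chaos. Fix $(t,x)$. By the Wiener isometry, the square of either left-hand side is bounded by a constant times
\begin{equation}\label{W1}
\sum_{\eps_1,\dots,\eps_k\in\{\pm1\}}\ \sum_{n_1,\dots,n_k}\ \prod_{j=1}^ka_{n_j}^2\cdot\E\Big|\Delta_{K,L}\big(\chi_T\,e^{i(\bar n\cdot x+\lambda t)}B\big)(t,x)\Big|^2,
\end{equation}
where $\bar n=\sum_jn_j$ and $\lambda=\sum_j\eps_j\jb{n_j}$. For the second one, the sum is restricted to $\max_j|n_j|>N$. Fix the signs, and restrict to $n_j\sim N_j$. By symmetry, we may assume $N_1\ge\dots\ge N_k$. Set $K_*=\min(K,N_1)$.

Let $k_{K,L}(t,n)$ be the kernel of $\Delta_{K,L}$ from Lemma \ref{LEM:mult}. It vanishes unless $\jb n<2K$. The spatial Fourier coefficients of $B$ are orthogonal in $L^2(\Omega)$. Hence the expectation in \eqref{W1} is a constant multiple of
\[
\sum_{n_0}\E\Big|\int e^{i\lambda t'}\phi(t')\,dt'\Big|^2,\qquad
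\phi(t')=k_{K,L}(t-t',\bar n+n_0)\,\chi_T(t')\,\widehat B(t',n_0).
\]
Put
\[
m(n_0)=\int\mathsf k_L(t-t')\,\chi_T(t')\,|\widehat B(t',n_0)|^2\,dt' .
\]
By Lemma \ref{LEM:mult} and the Cauchy-Schwarz inequality,
\begin{equation}\label{W2}
\|\phi\|_{L^1}^2\les m(n_0),\qquad\|\phi\|_{L^2}^2\les L\,m(n_0),\qquad\sum_{n_0}\E\,m(n_0)\les A^2\min(1,LT).
\end{equation}

\smallskip\noindent
$\bullet$ {\bf Case 1:} $k=1$. For each $n_0$, only $O(K_*^d)$ values of $n_1$ contribute. By \eqref{W2}, the contribution to \eqref{W1} is
\[
\les A^2\min(1,LT)\,N_1^{2\alpha}(K_*/N_1)^d\le A^2\min(1,LT)\,N_1^{-8\theta}K^{2\alpha_1}.
\]

\smallskip\noindent
$\bullet$ {\bf Case 2:} $k\ge2$. Fix $n_0,n_3,\dots,n_k$ and $n_{12}=n_1+n_2$. Then $\phi$ is fixed, and
\[
\lambda=\eps_1\jb{n_2-n_{12}}+\eps_2\jb{n_2}+\text{const}.
\]
Since $\phi$ is supported in $[-1,1]$, the Sobolev embedding on unit intervals gives
\[
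\sum_{\mu\in\Z}\ \sup_{|\lambda-\mu|\le1}|\widehat\phi(-\lambda)|^2\les\|\widehat\phi\|_{H^1(\R)}^2\les\|\phi\|_{L^2}^2 .
\]
We combine this with \eqref{count2}, and also use the trivial bound $|\widehat\phi|\les\|\phi\|_{L^1}$. By \eqref{W2}, we obtain
\[
\sum_{n_2\sim N_2}|\widehat\phi(-\lambda)|^2\les N_2^d\,\min\Big(1,\frac L{N_2}+\frac L{\jb{n_{12}}}\Big)\,m(n_0).
\]
The vector $n_{12}$ satisfies $|n_{12}|\les N_1$ and $|\bar n+n_0|\le2K$. It therefore ranges over $O(K_*^d)$ points, and the sum of $\jb{n_{12}}^{-1}$ over these points is $O(K_*^{d-1})$. Hence the contribution to \eqref{W1} is
\[
\les A^2\min(1,LT)\,\prod_{j=1}^kN_j^{2\alpha}\cdot\Big(\frac{K_*}{N_1}\Big)^d\min\Big(1,\frac L{\min(N_2,K_*)}\Big).
\]
We now use the three inequalities
\[
\min(1,y)\le y^\nu,\qquad\min(N_2,K_*)\ge\frac{N_2K_*}{N_1},\qquad
\prod_{j=1}^kN_j^{2\alpha}\le N_1^{-8\theta}N_1^{2\alpha_1}N_2^{2(p-2)\alpha_1}.
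\]
Since $2(p-2)\alpha_1-\nu=(p-3)\alpha_1\ge0$ and $d-\nu\ge\nu$, the contribution is
\[
\les A^2\min(1,LT)\,N_1^{-8\theta}\,N_1^\nu L^\nu\Big(\frac{K_*}{N_1}\Big)^{d-\nu}
\le A^2\min(1,LT)\,N_1^{-8\theta}(KL)^\nu .
\]

\smallskip
As $2\alpha_1\le\nu$, the last bound holds in both cases. We have $\min(1,LT)\le(LT)^{2\theta}$ and $\nu+2\theta=2(\beta-\theta)$. The lemma follows by summing over the dyadic scales, with $N_1\gtrsim N$ in the second estimate.
\end{proof}

\subsection{Proof of Proposition \ref{PROP:sto}}

We first prove
\begin{equation}\label{second}
\|\Delta_{K,L}\xi^{(w)}_{j,N}(t,x)\|_{L^2(\Omega)}\les T^\theta\,2^{-3\theta w}(KL)^{\beta-\theta},
\end{equation}
uniformly in $N$, $t$, and $x$. For $w=1$, only finitely many modes are involved, and \eqref{second} follows from \eqref{triv}. Let $w\ge2$. Then $\xi^{(w)}_{j,N}$ is either zero or the increment of $\xi_{j,\cdot}$ between $N''=2^{w-1}$ and some $N'\in(N'',2N'']$.

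\smallskip\noindent
$\bullet$ {\bf Case (A).} Here $\xi_{j,N}=\chi_TF^{(j)}(z_N)/j!$. By H\"older's inequality and Gaussian moment bounds,
\[
\|z_{N'}^k(t,x)-z_{N''}^k(t,x)\|_{L^2(\Omega)}\les2^{-sw},\qquad k\le p .
\]
Thus \eqref{second} follows from \eqref{triv}.

\smallskip\noindent
$\bullet$ {\bf Case (B).} We expand \eqref{xi} using $H_k(x+y;\sigma)=\sum_i\binom kiH_i(x;\sigma)y^{k-i}$. The term $c_pH_p(z_N)$ cancels against $\Box Z_N$. Hence $\xi_{j,N}$ is a linear combination, with coefficients independent of $N$, of the fields
\[
\chi_T\,H_k(z_N)\,\Psi_N^m,\qquad k\le p-1,\quad k+m\le p .
\]
By \eqref{Wick} and the Leibniz rule, $H_k(z_N)\Psi_N^m$ is in turn a linear combination of
\begin{equation}\label{terms}
H_{k-r}(z_N)\diamond B_N,\qquad B_N=\Psi_{r_1,N}\cdots\Psi_{r_m,N},\qquad r=r_1+\dots+r_m\le k .
\end{equation}

Since $r\le k\le p-m$, some $r_i$ can equal $p-1$ only if $m=1$ and $r=k=p-1$. In that case the term is $\Psi_{p-1,N}$ itself. Its increment obeys \eqref{second} by \eqref{triv} and the second estimate of Lemma \ref{LEM:contr}, because $\alpha_1\le\nu/2$.

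In all other cases, every $r_i$ is at most $p-2$. Lemma \ref{LEM:contr}, H\"older's inequality, and Lemma~\ref{LEM:poly}\,(i) then give
\[
\|B_{N'}(t,x)\|_{L^2(\Omega)}\les1,\qquad\|(B_{N'}-B_{N''})(t,x)\|_{L^2(\Omega)}\les2^{-3\theta w}.
\]
If $r=k$, we apply \eqref{triv}. If $r<k$, we write the increment of \eqref{terms} as
\[
\big(H_{k-r}(z_{N'})-H_{k-r}(z_{N''})\big)\diamond B_{N'}+H_{k-r}(z_{N''})\diamond(B_{N'}-B_{N''})
\]
and apply Lemma \ref{LEM:wick} to each term. This proves \eqref{second}.

\smallskip
Now fix $q\ge2$ with $\frac{d+1}q\le\frac\theta2$. For given $j$ and $w$, there are at most $2^w$ distinct fields $\xi^{(w)}_{j,N}$. By \eqref{Bern}, Lemma \ref{LEM:poly}\,(i), and \eqref{second},
\[
\E\sup_N\|\Delta_{K,L}\xi^{(w)}_{j,N}\|_{L^\infty_{t,x}}\les2^{\frac wq}K^{\frac{d+1}q}\,T^\theta\,2^{-3\theta w}(KL)^{\beta-\theta}.
\]
Multiplying by $2^{\theta w}(KL)^{-\beta}$ and summing, we obtain $\E\,\Xi\les T^\theta$.

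It remains to prove the convergence statements. Let $f_N$ be $z_N$ under (A), and let it be either $\Psi_N$ or $\jb\nabla^{-\alpha-\eps}z_N$ under (B). For $2^{w-1}<N\le2^w$, set $f=f_N-f_{2^{w-1}}$. For some $\eta,C>0$ and all $|t|\le1$, we have
\[
\|f(t,x)\|_{L^2(\Omega)}\les2^{-\eta w},\qquad\|\nabla_{t,x}f(t,x)\|_{L^2(\Omega)}\les2^{Cw}.
\]
For $\Psi_N$, the first bound is Lemma \ref{LEM:contr} with $r=0$; the others are immediate. On $[-1,1]\times\T^d$, the Gagliardo-Nirenberg inequality gives
\[
\|f\|_{L^\infty}\les\|f\|_{L^q}^{1-\frac{d+1}q}\|f\|_{W^{1,q}}^{\frac{d+1}q}.
\]
Together with Lemma \ref{LEM:poly}\,(i), for $q$ large this yields
\[
\E\max_{2^{w-1}<N\le2^w}\|f_N-f_{2^{w-1}}\|_{L^\infty}\les2^{-\eta w/2}.
\]
Summing over $w$, we conclude that $f_N$ converges uniformly, almost surely.\qed

\appendix

\section{Counting estimates}\label{SEC:A}

This is where the curvature of the light cone and the assumption $d\ge3$ are used. For $d=3$, estimates of this kind are proved in \cite[Section 4]{Br2}; see also \cite[Appendix A]{OWZ}.

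\begin{lemma}\label{LEM:A1}
Let $R\ge1$, $m\in\Z^d$, $\mu\in\R$, and $\eps_1,\eps_2\in\{\pm1\}$. Let $\mathcal S$ be the set of $n\in\Z^d$ with $|n|\le R$ and $|\eps_1\jb n+\eps_2\jb{n-m}-\mu|\le1$. Then
\begin{align}
\sum_{n\in\mathcal S}\frac1{\jb{n-m}}&\les\frac{R^{d-1}}{\jb m},\label{count1}\\
\#\mathcal S&\les R^d\Big(\frac1R+\frac1{\jb m}\Big).\label{count2}
\end{align}
\end{lemma}

\begin{proof}
Since $\jb{n-m}\les R+\jb m$ on $\mathcal S$, \eqref{count2} follows from \eqref{count1}. For $m=0$, \eqref{count1} is clear. Let $m\ne0$, and for $\zeta\in\R^d$ put $r_1=|\zeta|$ and $r_2=|\zeta-m|$. Replacing lattice points by unit cubes, we bound the sum by a constant times the integral of $r_2^{-1}$ over the set
\[
\{r_1\le CR,\ |\eps_1r_1+\eps_2r_2-\mu|\le C\}.
\]
Let $y$ be the coordinate along the line $\R m$, let $h$ be the distance to this line, and let $\omega\in S^{d-2}$ be the angular variable. Then $r_1^2=y^2+h^2$ and $r_2^2=(y-|m|)^2+h^2$. The Jacobian of $(y,h)\mapsto(r_1,r_2)$ is $|m|h/(r_1r_2)$, and so
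\[
d\zeta=h^{d-2}\,dy\,dh\,d\omega=h^{d-3}\,\frac{r_1r_2}{|m|}\,dr_1\,dr_2\,d\omega .
\]
We have $h\le r_1\les R$, and for each $r_1$ the variable $r_2$ lies in an interval of bounded length. The integral is therefore $\les R^{d-1}/|m|$.
\end{proof}

\begin{lemma}\label{LEM:A2}
Let $\Gamma$ be as in \eqref{Gamma}, with $n_j\sim N_j$.

\noindent\textup{(i)} If $M_1\ge M_2$ are the two largest of the $N_j$, then
\[
\Av_{n_1,\dots,n_p}\Gamma^2\les M_1^{-2}M_2^{-1}\log(2M_1).
\]
\textup{(ii)} If $M'=\max_{j\ge2}N_j$, then
\[
\Av_{n_2,\dots,n_p}(\Av_{n_1}\Gamma)^2\les(N_1M')^{-2}\log^2(2N_1).
\]
\end{lemma}

\begin{proof}
It suffices to treat each choice of signs separately.

(i) We may assume $N_1=M_1$ and $N_2=M_2$. Fix $n_3,\dots,n_p$ and $m=n_1+n_2$. This fixes $\bar n$. Splitting the range of $\kappa$ into unit intervals and using \eqref{count2}, we get
\[
\sum_{n_2}\jb\kappa^{-2}\les M_2^d\big(M_2^{-1}+\jb m^{-1}\big).
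\]
Both $m$ and $\bar n$ have size $O(M_1)$, and they differ by a fixed vector. Using $\jb{\bar n}^{-2}\jb m^{-1}\le\jb{\bar n}^{-3}+\jb m^{-3}$, we obtain
\[
\sum_m\jb{\bar n}^{-2}\big(M_2^{-1}+\jb m^{-1}\big)\les M_1^{d-2}M_2^{-1}+M_1^{d-3}\log(2M_1).
\]
Dividing by $M_1^dM_2^d$ and averaging over $n_3,\dots,n_p$ gives (i).

(ii) Fix $n_2,\dots,n_p$, and let $m=-(n_2+\dots+n_p)$, so that $\bar n=n_1-m$. As $n_1$ varies, $\kappa$ stays in an interval of length $O(N_1)$. Splitting this interval into unit intervals and using \eqref{count1}, we get
\[
\Av_{n_1}\Gamma\les\frac{\log(2N_1)}{N_1\jb m}.
\]
Finally, the average of $\jb m^{-2}$ over a frequency $n_j$ with $j\ge2$ and $N_j=M'$ is $O((M')^{-2})$, since $d\ge3$.
\end{proof}

\end{document}
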